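\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Dir}{\mathscr{D}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title{Series of metastable phases at fixed temperature:\\
the step rule and the sum of exit times}
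\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ferromagnetic lattice systems in dimension $d\ge2$ near a point where
several phases coexist. The temperature is low and fixed, and the field that
breaks coexistence tends to zero. We determine which metastable phases the heat
bath dynamics visits on its way to the stable one and which it skips. We prove
that the successive exit times are asymptotically independent and exponential,
that their means add, and that their exponents are given by an isoperimetric
problem. On the infinite lattice we identify the state of the system on all but
finitely many exponential time scales. As an application, we obtain the kinetic
phase diagram of the Blume--Capel model near its triple point.
\end{abstract}

\section{Introduction}

A system driven across a first order phase transition does not always move
directly to the stable phase. It may first settle in other metastable phases,
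one after the other. This observation is known as Ostwald's step rule
\cite{Os}. Stranski and Totomanow \cite{ST} proposed that the phase which
appears next is the one with the lowest nucleation barrier, so that a phase can
also be skipped. The mathematical problem is to derive from the microscopic
dynamics which phases are visited and how long each of them lasts.

For short range lattice systems this has been done in the limit of vanishing
temperature, with the pathwise and the potential theoretic approaches
\cite{OV,BdH}. The test case is the two dimensional Blume--Capel model. Cirillo
and Olivieri \cite{CO} found a line of parameters across which the mechanism of
the transition changes, and Manzo and Olivieri \cite{MO} treated the infinite
lattice. At zero chemical potential the model has two metastable states
\cite{CN}. Cirillo, Nardi and Spitoni \cite{CNS} proved that the mean exit times
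from two states in series add, and applied this rule to that case; see also
\cite{LL,LLM}. In this regime a metastable state is a single configuration and a
critical droplet has a fixed number of spins. The series structure is either
assumed or checked by listing paths.

Nucleation theory is concerned with a different regime, in which the temperature
is fixed and the field is small. Metastable states are then phases, the critical
droplet is large, and the barrier is a free energy. For the Ising model,
Schonmann \cite{Sc} found the order of the logarithm of the lifetime. In two
dimensions, Schonmann and Shlosman \cite{SS} computed the constant from the Wulff
construction, and Gaudilli\`ere, Milanesi and Vares \cite{GMV} proved the
exponential law. Bodineau, Graham and Wouts \cite{BGW} gave upper bounds of Wulff
type in every dimension. These works concern two phases. We know of no earlier
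result on a series of metastable phases of a short range model at fixed
temperature.

Here we treat this problem for nearest neighbor ferromagnets with any finite
number of phases, in every dimension $d\ge2$. An isoperimetric problem assigns
to each phase a barrier and a successor. On a torus proportional to the critical
droplet, the system follows the chain of successors, and the addition rule of
\cite{CNS} holds along it. On the infinite lattice, a phase occupies a range of
exponential time scales exactly when its barrier exceeds those of all the phases
below it.

The main difficulty is that barrier estimates do not determine the next phase.
Once a critical droplet has formed, the free energy drops by much more than the
height of any later barrier. A static bound therefore cannot prevent the system
from running past the phase it has nucleated, or from losing the core of the
droplet and stopping earlier. We exclude the first possibility with the four
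functions theorem \cite{AD}. We exclude the second by reversing time and using
Harris' inequality \cite{Ha}.

The proofs also draw on the $L^1$ theory of phase separation \cite{Bo,BIV,CP},
the exchange of disagreement clusters between two copies \cite{vdB,Sh}, and
canonical paths with a complementary configuration \cite{JS}. The comparison with
time dependent boxes, and the space--time count behind the factor $1/(d+1)$ in
infinite volume, come from \cite{Sc,SS}.

For the Blume--Capel model the variational problem can be solved. We find the
exact line across which the zero phase starts to be skipped. In two dimensions
it tends to the line of \cite{CO} as the temperature goes to zero. Our results
require a low temperature, and we do not compute the prefactors of the
individual exit times.

Section~\ref{s:model} contains the model and the results, which are proved in
Section~\ref{s:proofs}. Section~\ref{s:bc} is devoted to the Blume--Capel model.
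The equilibrium estimates are proved in two appendices.

\section{Model and results}
\label{s:model}

We introduce the spin system and its macroscopic free energy, define the series
of metastable phases, and then state the results on the dynamics.

\subsection{Ferromagnetic spin systems}

Fix $d\ge2$ and $n\ge1$. Spins take values in $\{0,\dots,n\}$. Let $J(s,s')\ge0$
be a symmetric interaction which vanishes exactly when $s=s'$ and is
\emph{ferromagnetic}, that is,
\begin{equation}
\label{ferro}
J(s\vee t,s'\vee t')+J(s\wedge t,s'\wedge t')\le J(s,s')+J(t,t').
\end{equation}
The Gibbs measure $\mu$ in a finite volume gives to $\sigma$ a weight
proportional to
\[
\exp\Big\{-\beta\sum_{\langle x,y\rangle}J(\sigma_x,\sigma_y)
+\sum_x\big[\psi(\sigma_x)+h\varphi(\sigma_x)\big]\Big\}.
\]
By Pirogov--Sinai theory \cite{Za,FV}, for every $\beta\ge\beta_0(J,d)$ there is a
unique small $\psi$, up to an additive constant, for which at $h=0$ the constant
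boundary conditions produce $n+1$ coexisting phases $\mu_0,\dots,\mu_n$. They
satisfy $\mu_i(\sigma_0=i)>19/20$, and by \eqref{ferro} they are stochastically
increasing in $i$.

We fix such $\beta$ and $\psi$, and a function $\varphi$. Unless otherwise stated,
limits are taken as $h\downarrow0$. To first order, the field raises the pressure
of the phase $i$ by $hp_i$, where
\[
p_i:=\mu_i(\varphi(\sigma_0)).
\]

The dynamics $X_t$ is the heat bath dynamics: each spin is resampled at rate one
from its conditional Gibbs law. By \eqref{ferro} it is monotone in the initial and
boundary conditions. We write $\underline0$ for the lowest configuration, $\Dir$
for the Dirichlet form with respect to $\mu$, and $\capa(A,A')$ for the minimum of
$\Dir(f)$ over functions equal to one on $A$ and to zero on $A'$.

\subsection{Examples}

Any convex function of $|s-s'|$ which is positive away from zero and vanishes at
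zero is an admissible interaction. The choice $J(s,s')=(s-s')^2$ gives the
Blume--Capel model of spin $n/2$, and $J(s,s')=|s-s'|$ gives a solid--on--solid
model with $n+1$ layers. The case $n=1$ is the Ising model. Our subject is
$n\ge2$.

\subsection{Free energy landscape}

Put
\[
N:=\lfloor1/h\rfloor,\qquad a:=N^{d-1},\qquad \gamma:=(d-1)/d,
\]
and consider the torus of side $\ell N$, with $\ell$ a fixed integer. The
\emph{window} of a site is the cube of radius $\lfloor\sqrt N\rfloor$ around it.
The \emph{profile} $u_\sigma(y)$ is the median of $\sigma$ in the window of
$\lfloor Ny\rfloor$. It is increasing in $\sigma$, and belongs to the space $\cX$
of measurable functions from $(\RR/\ell\ZZ)^d$ to $\{0,\dots,n\}$. We equip $\cX$
with the $L^1$ distance and denote open balls by $B(u,r)$. A set of profiles is
identified with the set of configurations whose profile lies in it. One update
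moves the profile by $o(1)$.

For a norm $\tau$ on $\RR^d$, let $\Per_\tau(E)$ be the integral of $\tau(\nu)$ over
the reduced boundary of $E$, where $\nu$ is the normal. It is $+\infty$ if $E$
does not have finite perimeter.

\begin{theorem}
\label{t:ldp}
There are norms $\tau_1,\dots,\tau_n$, depending only on $J,\beta,d$, with the
following property. Set
\begin{equation}
\label{free}
\cP(u):=\sum_{l=1}^n\Per_{\tau_l}(\{u\ge l\}),\qquad
\cF(u):=\cP(u)-\int p_{u(y)}\,dy .
\end{equation}
Under $\mu$, the profile satisfies the large deviation principle in $\cX$ with
speed $a$ and good rate function $\cF-\min\cF$.
\end{theorem}

In particular, the surface tension between two phases $i<j$ is
$\tau_{i+1}+\dots+\tau_j$ in every direction. This is Antonov's rule of perfect
wetting, which was studied for the Blume--Capel model in \cite{BL} and, with
correlation inequalities, in \cite{DMMR}.

We carry the usual notions for energy landscapes over to $\cF$. The
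\emph{communication height} $\Phi(u,v)$ is the least $E$ such that $u$ and $v$ lie
in the same connected component of the compact set $\{\cF\le E\}$. The
\emph{stability level} of $u$ is
\[
V_u:=\inf\{\Phi(u,v):\cF(v)<\cF(u)\}-\cF(u).
\]

\subsection{Series of metastable phases}

\begin{condition}
\label{c:stable}
The highest phase is the stable one: $p_n>p_i$ for all $i<n$.
\end{condition}

A \emph{droplet in the phase $i$} is a measurable $u:\RR^d\to\{i,\dots,n\}$ equal to
$i$ outside a bounded set. Its bulk gain is $\cG_i(u):=\int(p_{u(y)}-p_i)\,dy$. With
$\inf\emptyset=\infty$, define
\begin{equation}
\label{kappa}
\kappa_i^j:=\inf\{\cP(u):u\le j,\ \cG_i(u)=1\},\qquad
\kappa_i:=\kappa_i^n,\qquad
\Gamma_i:=\frac{\gamma^{d-1}}{d}\,\kappa_i^d ,
\end{equation}
where $u$ runs over such droplets. The \emph{barrier} $\Gamma_i$ is the maximum
over $t$ of $\kappa_it^{d-1}-t^d$, the free energy of an optimal droplet dilated
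by $t$. It is positive by the isoperimetric inequality. It is finite for $i<n$,
and $\Gamma_n=\infty$.

For $i<n$, the \emph{successor} $j(i)$ is the least $j$ with
$\kappa_i^j=\kappa_i$. The \emph{series} is the sequence
\[
0=i_0<i_1<\dots<i_m=n,\qquad i_{k+1}=j(i_k).
\]
The next condition excludes ties between droplets with different cores.

\begin{condition}
\label{c:ties}
For each $i<n$ in the series, every sequence of droplets with $\cG_i(u)=1$ and
$\cP(u)\to\kappa_i$ satisfies $|\{u>j(i)\}|\to0$.
\end{condition}

\begin{proposition}
\label{p:var}
Assume Condition~\ref{c:stable}.
\begin{enumerate}
\item[(a)] Condition~\ref{c:ties} holds for Lebesgue almost every $\varphi$.
\item[(b)] Suppose that $\tau_l=t_l\tau$ for all $l$, and let $w$ be the least
$\tau$--perimeter of a set of unit volume. Then, for $i<n$,
\[
\kappa_i=w\min_{j>i:\ p_j>p_i}\frac{t_{i+1}+\dots+t_j}{(p_j-p_i)^\gamma}.
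\]
If the minimizer is unique, it is $j(i)$, and Condition~\ref{c:ties} holds
at $i$.
\end{enumerate}
\end{proposition}

Part (b) is the selection rule of Stranski and Totomanow.

It remains to say when the system has settled in a phase. Given
$\rho,\theta>0$, let
\[
W_i:=B(i,\rho),\qquad \pi_i:=\mu(\,\cdot\,|\,W_i),\qquad t_0:=e^{\theta a}.
\]
The \emph{metastable set} $A_i\subset W_i$ consists of the configurations from which
the system thermalizes in $W_i$, in the sense that
\begin{equation}
\label{core}
\PP_\sigma(X_t\in W_i\text{ for all }t\le t_0)\ge1-h^{d+1},\qquad
\|\PP_\sigma(X_{t_0}\in\cdot)-\pi_i\|_{\rm TV}\le h^{d+1}.
\end{equation}
Let $\zeta_i$ be the hitting time of $A_i$. The \emph{mean exit time} from the
phase $i$ is
\[
T_i:=\EE_{\pi_i}\big[\min_{l\ne i}\zeta_l\big].
\]

\subsection{Main results}

In the first two theorems we assume Conditions~\ref{c:stable} and~\ref{c:ties}. We
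take $\rho$ small enough, and then $\theta$ small enough and $\ell$ large enough.

\begin{theorem}[Step rule]
\label{t:step}
We have $\pi_i(A_i)\to1$ for every $i$. For the process started at
$\underline0$, with probability tending to one, the successive different
metastable sets visited up to time $\zeta_n$ are exactly
$A_{i_0},A_{i_1},\dots,A_{i_m}$.
\end{theorem}

\begin{theorem}[Sum of exit times]
\label{t:sum}
For each $i<n$ in the series,
\begin{equation}
\label{mean}
T_i=\frac{\mu(W_i)}{\capa(A_i,\bigcup_{l\ne i}A_l)}\,[1+o(1)],\qquad
\lim_{\ell\to\infty}\limsup_{h\downarrow0}\big|h^{d-1}\log T_i-\Gamma_i\big|=0 .
\end{equation}
Under $\PP_{\underline0}$, the variables $(\zeta_{i_{k+1}}-\zeta_{i_k})/T_{i_k}$,
$0\le k<m$, converge in law to independent exponential variables of mean one.
Moreover,
\begin{equation}
\label{addition}
\EE_{\underline0}[\zeta_n]=(T_{i_0}+\dots+T_{i_{m-1}})\,[1+o(1)].
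\end{equation}
\end{theorem}

No ordering of the barriers is assumed. They may be equal, as in \cite{CNS}, or
decrease along the series.

\begin{theorem}[Infinite volume]
\label{t:inf}
Assume Condition~\ref{c:stable}. Let $\alpha>0$ be such that $(d+1)\alpha$ is not
one of the $\Gamma_i$, and put
\[
k(\alpha):=\min\{k:\Gamma_k>(d+1)\alpha\}.
\]
For the process on $\ZZ^d$ started at $\underline0$, the law at time
$\exp\{\alpha/h^{d-1}\}$ converges weakly to $\mu_{k(\alpha)}$.
\end{theorem}

\section{Proof of results}
\label{s:proofs}

Theorem~\ref{t:ldp} is proved in Appendix~\ref{s:tension}. We use it here together
with the bounds of Appendix~\ref{s:bounds}, where the terms \emph{negligible},
\emph{impure site} and \emph{large cluster} are defined. Constants $c,C>0$ do not
depend on $h$, and estimates are meant for small $h$.

Besides the torus we need \emph{boxes}. A box is a set $\Lambda$ which contains the
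cube $\{0,\dots,\ell N-1\}^d$ and lies within distance one of it, with all outside
spins frozen to $0$. Profiles then live on $[0,\ell)^d$, and they are extended by
$0$ when $\cP$ is computed. Theorem~\ref{t:ldp} holds for every sequence of boxes,
so the estimates below are uniform in the choice of the box.

In both geometries we normalize $\min\cF=0$. By stationarity, for any set $\cN$ of
configurations,
\begin{equation}
\label{visit}
\PP_\mu(X\text{ visits }\cN\text{ before time }t)\le(1+CN^dt)\,\mu(\cN).
\end{equation}

\subsection{The variational problem}

\begin{proof}[Proof of Proposition~\ref{p:var}]
Write $x_l=|\{u=l\}|$ for $l>i$.

(a) By scaling, $\kappa_i^{-1/\gamma}$ is the supremum of $\sum_l(p_l-p_i)x_l$ over
droplets with $\cP(u)=1$. This is the support function of a bounded set, so it is
differentiable at almost every $p$. At such a point all maximizing sequences have
the same limiting vector $(x_l)$, and one of them satisfies $u\le j(i)$. Finally,
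the linear map $\varphi\mapsto p$ is diagonally dominant, hence invertible.

(b) The Wulff inequality and the reverse Minkowski inequality for the exponent
$\gamma<1$ give
\[
\cP(u)^{1/\gamma}\ge w^{1/\gamma}\Big[\sum_{l>i}t_l\Big(\sum_{j\ge l}x_j\Big)^\gamma\Big]^{1/\gamma}
\ge w^{1/\gamma}\sum_{j>i}(t_{i+1}+\dots+t_j)^{1/\gamma}x_j .
\]
Equality holds for a Wulff shape filled with a single phase. All the claims follow
by comparing the last sum with $\cG_i(u)=\sum_j(p_j-p_i)x_j$.
\end{proof}

\begin{lemma}
\label{l:record}
If $k$ belongs to the series, or $k=k(\alpha)$, then $p_k>p_l$ for all $l<k$.
\end{lemma}

\begin{proof}
Let $l$ be the first maximizer of $p$ on $\{i,\dots,j(i)\}$. Replacing a droplet
$u\le j(i)$ by $u\wedge l$ does not increase $\cP$ and does not decrease $\cG_i$.
Hence $l=j(i)$, and the first claim follows by induction.

Now let $l$ be the first maximizer of $p$ on $\{0,\dots,k\}$, with $k=k(\alpha)$.
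A droplet $u$ in the phase $l$ satisfies $\cG_l(u)\le\cG_k(u\vee k)$ and
$\cP(u)\ge\cP(u\vee k)$. Hence $\Gamma_l\ge\Gamma_k$, which forces $l=k$.
\end{proof}

\subsection{A local Poincar\'e inequality}

The first lemma shows that there is no bottleneck of surface order between
configurations with nearly the same profile.

\begin{lemma}
\label{l:poinc}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $f$ and $\cN$,
\begin{equation}
\label{super}
\mu(f^2\mathbf 1_\cN)\le e^{\varepsilon a}\Dir(f)+\mu(\cN)e^{C_\varepsilon a}\mu(f^2).
\end{equation}
For all $\varepsilon,M>0$ there is $r_0>0$ such that, for all $u$ and $f$,
\begin{equation}
\label{poinc}
\min_{z\in\RR}\mu\big((f-z)^2\mathbf 1_{B(u,2r_0)}\big)
\le e^{\varepsilon a}\Dir(f)+e^{-Ma}\mu(f^2)=:\Dir^*(f).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bar f$ be the conditional expectation of $f$ given the spins on a grid of
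coordinate hyperplanes with spacing $\eta N$. Given these spins, $\mu$ is a product
over the cells. In each cell the spectral gap is at least
$\exp\{-C(\eta N)^{d-1}\}$, for any boundary condition \cite{Sc,Ma}. Also, every
configuration of the grid has probability at least $e^{-Ca/\eta}$. For small $\eta$
we obtain
\begin{equation}
\label{split}
\mu((f-\bar f)^2)\le\tfrac12e^{\varepsilon a}\Dir(f),\qquad
\|\bar f\|_\infty^2\le\tfrac12e^{C_\varepsilon a}\mu(f^2).
\end{equation}
This proves \eqref{super}.

It suffices to prove \eqref{poinc} with $3\varepsilon$ in place of $\varepsilon$. By
\eqref{super} we may assume that $\mu(B(u,2r_0))\ge e^{-M'a}$, where
$M'=M+C_\varepsilon$. Put $C_0=4n+2$. Among the radii $r=2r_0C_0^k$, with
$0\le k\le M'/\varepsilon$, there is one for which
\begin{equation}
\label{doubling}
\mu(B(u,C_0r))\le e^{\varepsilon a}\mu(B(u,r)).
\end{equation}
Call a pair $\sigma,\sigma'\in B(u,r)$ \emph{good} if each of the two has at most
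$rN^d$ impure sites, and at most $3rN^d$ sites lie in large clusters. By
Lemma~\ref{l:typical}, for a suitable cluster threshold $R$ the other pairs form a
negligible set.

For a good pair, we order the set $D=\{\sigma\ne\sigma'\}$ by a rule which depends
only on $D$. By averaging over translations, choose a grid of spacing $r^{1/d}N$
which cuts at most $Cr^\gamma a$ edges of large clusters. List first the small
clusters, one after the other. Then list the remaining sites cell by cell, in
lexicographic order inside each cell. Every initial segment of this order is
joined to the rest of $D$ by at most $Cr^\gamma a$ edges.

Exchange the two spins at the sites of $D$ in this order. This gives a path $\xi$
from $\sigma$ to $\sigma'$ and a complementary path $\xi'$ from $\sigma'$ to
$\sigma$. By Lemma~\ref{l:swap}, at every step
\[
\mu(\sigma)\mu(\sigma')\le e^{Cr^\gamma a}\mu(\xi)\mu(\xi').
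\]
If a site is pure for $\sigma$ and $\sigma'$ with the same median, then $\xi'$ has
that median there too. Hence $\xi'\in B(u,C_0r)$. Moreover, $\xi$, $\xi'$ and the
site being updated determine the pair $(\sigma,\sigma')$. The Cauchy--Schwarz
inequality along the paths therefore gives
\[
\sum_{\text{good pairs}}\mu(\sigma)\mu(\sigma')[f(\sigma)-f(\sigma')]^2
\le CN^de^{Cr^\gamma a}\mu(B(u,C_0r))\,\Dir(f).
\]
For the other pairs, write $f=(f-\bar f)+\bar f$ and use \eqref{split}. They
contribute at most $Ce^{\varepsilon a}\mu(B(u,r))\Dir(f)$, plus a negligible multiple
of $\mu(f^2)$. Divide by $\mu(B(u,r))$, use \eqref{doubling}, and take $r_0$ small.
\end{proof}

\begin{lemma}
\label{l:chain}
\begin{enumerate}
\item[(a)] Let $\nu_u$ denote $\mu$ conditioned on a ball around $u$ of fixed radius
at most $r_0$. If $\Phi(u,v)<E$, then
$(\nu_uf-\nu_vf)^2\le e^{Ea}\Dir^*(f)$.
\item[(b)] For all $\varepsilon,E>0$ there is $r>0$ such that any
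$u,v\in\{\cF\le E\}$ at distance less than $r$ satisfy
$\Phi(u,v)\le\cF(u)\vee\cF(v)+\varepsilon$.\end{enumerate}
\end{lemma}

\begin{proof}
(a) Join $u$ to $v$ by finitely many steps of length less than $r_0$ inside
$\{\cF\le\Phi(u,v)\}$. The ball around each point of the chain has measure at least
$e^{-(\Phi(u,v)+o(1))a}$. Apply \eqref{poinc} to each step.

(b) Put $E'=\cF(u)\vee\cF(v)+\varepsilon$ and suppose that $\Phi(u,v)>E'$. Then
$\{\cF\le E'\}$ splits into two disjoint compact sets, containing $u$ and $v$
respectively. Let $f$ be the indicator of a small neighborhood of the first. By
Theorem~\ref{t:ldp}, $\Dir(f)\le e^{-E'a}$, while the left side of \eqref{poinc} is
at least $e^{-(E'-\varepsilon+o(1))a}$ if $r\le r_0$. This contradicts
\eqref{poinc} with parameters $\varepsilon/2$ and $M=E+\varepsilon+1$.
\end{proof}

\subsection{Wells and thermalization}

\begin{definition}
Finitely many open sets $W_s\subset\cX$, with points $u_s\in W_s$, are
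\emph{wells at level $\theta$} if the following holds for some
$0<\varepsilon<\theta_1<\theta$.
\begin{enumerate}
\item[(W1)] $\cF\ge\cF(u_s)$ on $W_s$, and $\cF>\cF(u_s)+\theta$ on $\partial W_s$.
\item[(W2)] The bottoms $M_s:=\{u\in W_s:\cF(u)=\cF(u_s)\}$ are disjoint, and
$\Phi(u,u_s)<\cF(u)+\theta_1$ for $u\in M_s$.
\item[(W3)] If $\cF(u)\le C_\varepsilon+1$, there is $s$ with
$\cF(u_s)\le\cF(u)$ and $\Phi(u,u_s)<\cF(u)+\theta_1$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{l:wells}
\begin{enumerate}
\item[(a)] In a box there are wells at arbitrarily small levels, with
$\cF(u_s)\le C_\varepsilon+1$.
\item[(b)] There is $c_0>0$, independent of $\ell$, such that for small $\rho$ the
balls $B(i,\rho)$ on the torus are wells at every level $\theta<c_0\rho^\gamma$. In
this case the conclusion of (W3) holds for all $\theta_1>0$ and all $u$ with
$\cF(u)<\infty$.
\end{enumerate}
\end{lemma}

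\begin{proof}
(a) Fix $\varepsilon$. Consider families $(u_s)$ in $\{\cF\le C_\varepsilon+1\}$ such
that
\[
V_{u_s}>\varepsilon,\qquad
\Phi(u_s,u_{s'})>\cF(u_s)\vee\cF(u_{s'})+\varepsilon\quad(s\ne s').
\]
By Lemma~\ref{l:chain}(b) and compactness, their cardinality is bounded. Take a
maximal family. Choose $\varepsilon<\theta'<\theta_1<\theta<\theta''<2\varepsilon$ so
that the inequalities above remain true with $\theta''$ in place of $\varepsilon$.

Given $u$ as in (W3), let $v$ minimize $\cF$ on the component of $u$ in
$\{\cF\le\cF(u)+\theta'\}$. Then $V_v>\varepsilon$. By maximality,
$\Phi(v,u_s)\le\cF(v)\vee\cF(u_s)+\varepsilon$ for some $s$. Since both stability
levels exceed $\varepsilon$, we have $\cF(v)=\cF(u_s)$. This proves (W3).

In the compact set $\{\cF\le\cF(u_s)+\theta\}$, the component of $u_s$ has
arbitrarily small neighborhoods which are relatively open and closed. By
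Lemma~\ref{l:chain}(b) we can choose one on which
$\Phi(\cdot,u_s)\le\cF(u_s)+\theta''$. Let $W_s$ be a small neighborhood of it in
$\cX$. Then (W1) holds, because $V_{u_s}>\theta''$. For $u\in M_s$, the index given
by (W3) must be $s$, because of the separation of the family. This gives (W2).

(b) By the isoperimetric inequality, $\cF(u)-\cF(i)\ge c_0\|u-i\|_1^\gamma$ near the
constant $i$. This gives (W1) and (W2).

Given $u$, let $K$ be its component in $\{\cF\le\cF(u)+\theta_1/2\}$. Among the
minimizers of $\cF$ on $K$, let $v$ have the largest integral. Let $v_z$ be its
translate by a small vector $z$. Perimeters are submodular, so
\[
\cF(v\vee v_z)+\cF(v\wedge v_z)\le2\cF(v).
\]
By Lemma~\ref{l:chain}(b), any profile close to $v$ with free energy at most
$\cF(v)$ lies in $K$. It follows that $v\vee v_z$ and $v\wedge v_z$ are both
minimizers on $K$. By the choice of $v$ we get $v_z=v$ for all small $z$. Thus $v$
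is constant, which proves (W3).
\end{proof}

Given wells, define $\pi_s=\mu(\cdot|W_s)$, $t_0=e^{\theta a}$, the sets $A_s$ by
\eqref{core}, and their hitting times $\zeta_s$. For a set $\cR$ of indices, put
$A_\cR=\bigcup_{s\in\cR}A_s$. By Theorem~\ref{t:ldp}, $\pi_s$ gives mass at most
$e^{-ca}$ to the complement of any fixed neighborhood of $M_s$. In particular, the
sets $A_s$ are disjoint.

\begin{lemma}
\label{l:therm}
There is $c>0$ such that the following holds.
\begin{enumerate}
\item[(a)] Under $\PP_{\pi_s}$ the process leaves $W_s$ before time $t_0e^{ca}$ with
probability at most $e^{-ca}$. Moreover, $\pi_s(A_s)\ge1-e^{-ca}$.
\item[(b)] For every $\sigma$, $\PP_\sigma(\min_s\zeta_s>t_0/2)\le\exp\{-e^{ca}\}$.
\item[(c)] For $\sigma,\sigma'\in A_s$,
$\PP_\sigma(X_{2t_0}=\sigma')\ge\pi_s(\sigma')/2$.
\item[(d)] If $s\in\cR$ and $s'\notin\cR$, then
$\capa(A_\cR,A_{\cR^c})\ge e^{-(\Phi(u_s,u_{s'})+o(1))a}$.
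\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from (W1), Theorem~\ref{t:ldp} and \eqref{visit}.

Use \eqref{poinc} with a large $M$ and with $\varepsilon'$ so small that
$\theta_2:=\theta_1+4\varepsilon'<\theta$. For each $u$ of finite free energy, choose
a ball $B_u$ around $u$, of radius at most $r_0$, on whose closure
$\cF\ge\cF(u)-\varepsilon'$. If $u\in M_s$, require also $B_u\subset W_s$. Let
$\nu_u=\mu(\cdot|B_u)$. Whenever $\Phi(u,u_s)<\cF(u)+\theta_1$,
Lemma~\ref{l:chain}(a) gives
\begin{equation}
\label{attach}
\mu\big((f-\nu_{u_s}f)^2\mathbf 1_{B_u}\big)\le e^{(\theta_1+2\varepsilon')a}\Dir^*(f).
\end{equation}
Cover $\{\cF\le C_\varepsilon+1\}$ by finitely many of these balls, and apply
\eqref{super} to the complement. By (W3),
\begin{equation}
\label{global}
\mu(f^2)\le e^{\theta_2a}\Dir(f)+e^{2\varepsilon'a}\sum_s\mu(B_{u_s})(\nu_{u_s}f)^2 .
\end{equation}

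Hence only boundedly many eigenvalues $\lambda_k$ of minus the generator lie below
$e^{-\theta_2a}$. There are $e^{O(N^d)}$ eigenvalues in all. So the densities
$g_\sigma=\PP_\sigma(X_{t_0}=\cdot)/\mu(\cdot)$ satisfy
\[
\sum_\sigma\mu(\sigma)\Dir(g_\sigma)=\sum_k\lambda_ke^{-2\lambda_kt_0}\le\frac C{t_0},
\qquad
\sum_\sigma\mu(\sigma)\mu(g_\sigma^2)=\sum_ke^{-2\lambda_kt_0}\le C .
\]
Let $W_s'$ be a finite union of balls $B_u$, $u\in M_s$, which covers $M_s$. By
\eqref{attach} and the Cauchy--Schwarz inequality,
\[
\sum_\sigma\pi_s(\sigma)\Big[\mu\big(|g_\sigma-\nu_{u_s}g_\sigma|\mathbf 1_{W_s'}\big)\Big]^2
\le Ce^{(\theta_1+2\varepsilon')a}\sum_\sigma\mu(\sigma)\Dir^*(g_\sigma)\le e^{-ca}.
\]
Also, $\pi_s(W_s\setminus W_s')$ and $\PP_{\pi_s}(X_{t_0}\notin W_s')$ are at most
$e^{-ca}$. Markov's inequality completes the proof of (a).

Since $\pi_s(B_{u_s})=e^{-o(a)}$, part (a) gives $\nu_{u_s}(A_s)\to1$. Together with
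Lemma~\ref{l:chain}(a), this proves (d).

If $f$ vanishes on all the sets $A_s$, the same fact and \eqref{poinc} give
$\mu(B_{u_s})(\nu_{u_s}f)^2\le2\Dir^*(f)$. Then \eqref{global} yields
$\mu(f^2)\le Ce^{\theta_2a}\Dir(f)$. This bounds from below the principal eigenvalue
of the killed process. Since $\min_\sigma\mu(\sigma)\ge e^{-CN^d}$, part (b) follows.

Finally, by reversibility, the Cauchy--Schwarz inequality and \eqref{core},
\[
\frac{\PP_\sigma(X_{2t_0}=\sigma')}{\mu(\sigma')}=\mu(g_\sigma g_{\sigma'})
\ge\frac{\mu((g_\sigma\wedge g_{\sigma'})\mathbf 1_{W_s})^2}{\mu(W_s)}
\ge\frac1{2\mu(W_s)},
\]
which is (c).
\end{proof}

For $s\ne s'$, let $q_{ss'}$ be the stationary rate of jumps out of $A_s$ after which
the first metastable set to be hit is $A_{s'}$. Reversibility gives
$q_{ss'}=q_{s's}$, and $\capa(A_\cR,A_{\cR^c})$ is the sum of $q_{ss'}$ over
$s\in\cR$ and $s'\notin\cR$. By Lemma~\ref{l:therm}(b),
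\begin{equation}
\label{flux}
q_{ss'}\le CN^d\,\PP_\mu(X_0\in A_s,\ \zeta_{s'}\le t_0)+\exp\{-e^{ca}\}.
\end{equation}

\subsection{The step rule and the addition rule}

We work on the torus. Let $i<n$ be in the series, let $j=j(i)$, and put
$q_i=\sum_{l\ne i}q_{il}$. The next lemma derives the series structure.

\begin{lemma}
\label{l:select}
We have $q_{il}=o(q_i)$ for every $l\notin\{i,j\}$. Moreover,
$a^{-1}\log[\mu(W_i)/q_i]$ tends to $\Gamma_i$ when $h\downarrow0$ and then
$\ell\to\infty$, in the sense of \eqref{mean}.
\end{lemma}

\begin{proof}
In this proof the constants in the exponents do not depend on $\ell$ or $\theta$.

\smallskip\noindent\emph{The barrier.}
Put $g=(\gamma\kappa_i)^d$, so that $\kappa_ig^\gamma=d\Gamma_i$ and
$g=(d-1)\Gamma_i$. By the isoperimetric inequality there is $v_0$ such that every
droplet with $|\{u>i\}|\ge v_0/2$ has $\cP(u)\ge d\Gamma_i+1$. Define
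\[
Y(u)=\max\Big\{\frac{\cG_i(u\vee i)}g,\ \frac{|\{u>i\}|}{v_0}\Big\},\qquad
\Sigma=\{Y=1\}.
\]
For small $\rho$ and large $\ell$, we have $Y<1/2$ on $W_l$ for $l\le i$, and $Y>2$
on $W_l$ for $l>i$.

By Lemma~\ref{l:record}, $\cF(u)\ge\cF(u\vee i)$. If $Y(u)\le2$, cut the torus along
$d$ coordinate hyperplanes, chosen by averaging. This turns $u\vee i$ into a droplet
in $\RR^d$ and increases $\cP$ by at most $C/\ell$. Therefore, for small $\delta$,
\begin{equation}
\label{neck}
\cF(u)-\cF(i)\ge\Gamma_i-C\delta-C/\ell
\qquad\text{if }\operatorname{dist}(u,\Sigma)\le\delta .
\end{equation}
The test function $\mathbf 1_{\{Y<1\}}$ now gives
$q_i\le\mu(W_i)e^{-(\Gamma_i-C/\ell-o(1))a}$.

Conversely, fix $\eta>0$ and dilate a nearly optimal droplet. For large $\ell$ this
gives a continuous path from $i$ to a profile of lower free energy, with height
less than $\cF(i)+\Gamma_i+\eta$. By Lemma~\ref{l:wells}(b),
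$\Phi(i,l)<\cF(i)+\Gamma_i+\eta$ for some $l\ne i$. Lemma~\ref{l:therm}(d) gives
$q_i\ge\mu(W_i)e^{-(\Gamma_i+\eta)a}$.

This proves the second assertion. For the first one it suffices to show that, for
small $\theta$ and large $\ell$,
\begin{equation}
\label{goal}
q_{il}\le\mu(W_i)e^{-(\Gamma_i+c)a},\qquad l\notin\{i,j\}.
\end{equation}
For $l<i$ this follows from $q_{il}=q_{li}\le CN^d\mu(W_l)$ and $p_l<p_i$.

\smallskip\noindent\emph{The phases $i<l<j$.}
We estimate $q_{li}$. For the process started at $\sigma\in A_l$, consider the events
\[
\cA=\Big\{\int(u_{X_t}-l)_+<\rho\ \text{ for all }t\le t_0\Big\},\qquad
\cB=\Big\{\int(u_{X_t}-i)_+<\rho\ \text{ for some }t\le t_0\Big\}.
\]
Both are decreasing. For a monotone single site dynamics with a deterministic
initial state, decreasing events are positively correlated \cite{Ha}. Since
$\PP_\sigma(\cA)\ge1/2$,
\[
\PP_\sigma(\zeta_i\le t_0)\le\PP_\sigma(\cB)\le2\PP_\sigma(\cA\cap\cB).
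\]
On $\cA\cap\cB$ the process comes within $o(1)$ of $\Sigma$ while
$\int(u-l)_+<\rho$. A droplet with this property satisfies
$\cP(u)\ge\cP(u\wedge l)\ge\kappa_i^l(\cG_i(u)-C\rho)_+^\gamma$. As
$\kappa_i^l>\kappa_i$, for small $\rho$ the bound \eqref{neck} improves by a positive
constant on such profiles. Now \eqref{visit} and \eqref{flux} give \eqref{goal}.

\smallskip\noindent\emph{The phases $l>j$.}
The function
\[
f(\sigma)=\PP_\sigma\Big(\int(u_{X_t}-j)_+\ge\rho\ \text{ for some }t\le t_0\Big)
\]
is increasing. If $\theta<c_1:=c_0\rho^\gamma/2$, then $\pi_j(f)\le e^{-c_1a}$, by
\eqref{visit} and Lemma~\ref{l:wells}(b). Let $\cN$ be the set of configurations
with $Y\ge1$ which can be reached from $\{Y<1\}$ by one update. Their profiles are
within $o(1)$ of $\Sigma$. By \eqref{flux} and the Markov property,
\[
q_{il}\le CN^{2d}t_0\,\mu(f\mathbf 1_\cN)+\exp\{-e^{ca}\}.
\]
Fix $\delta>0$ much smaller than $\rho$ and $c_1$. On the part of $\cN$ where
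$\int(u-j)_+\ge\delta$, Condition~\ref{c:ties} improves the bound
$\Gamma_i-C/\ell-o(1)$ of \eqref{neck} by a positive constant. This part therefore
gives a contribution of the form \eqref{goal}.

Let $\cN'$ be the remaining part of $\cN$, and let $\cN''=B(j,\delta)$. Remove from
both the negligible set of configurations with more than $\delta N^d$ impure
sites. Take $\sigma\in\cN'$ and $\sigma'\in\cN''$. By Lemma~\ref{l:four},
$\sigma\vee\sigma'$ lies in $W_j$, and $\sigma\wedge\sigma'$ has its profile within
$C\delta$ of $\Sigma$. The same lemma and \eqref{neck} give
\[
\mu(f\mathbf 1_{\cN'})\,\mu(\cN'')\le
\mu(f\mathbf 1_{W_j})\;\mu(W_i)\,e^{-(\Gamma_i-C\delta-C/\ell-o(1))a}.
\]
Since $\mu(\cN'')=\mu(W_j)e^{o(a)}$, we gain the factor $\pi_j(f)\le e^{-c_1a}$. This
proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:step} and~\ref{t:sum}]
By Lemma~\ref{l:therm}(a), $\pi_l(A_l)\to1$ for all $l$. Fix $i<n$ in the series.
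Put $\zeta=\min_{l\ne i}\zeta_l$ and $S(t)=\PP_{\pi_i}(\zeta>t)$, and define $T$ by
$S(T)=1/e$. By Lemma~\ref{l:therm}(a), $T/t_0\to\infty$.

From any configuration the process returns to a metastable set within time $t_0$,
by Lemma~\ref{l:therm}(b). From $A_i$ it can be coupled, after a further time
$t_0$, with the process started from $\pi_i$. Hence, uniformly in $t$ and $t'$,
\[
S(t+t'+2t_0)\le S(t)S(t')+o(1),\qquad S(t+t')\ge S(t+t_0)S(t')-o(1).
\]
Every limit point of the monotone functions $t\mapsto S(tT)$ is thus
multiplicative, and equals $e^{-t}$. Also $\sup_\sigma\PP_\sigma(\zeta>2T)\le1/2$,
so $\zeta/T$ is uniformly integrable. It follows that $T_i\sim T$. It also follows
that, uniformly over starting points in $A_i$, the variable $\zeta/T_i$ tends in
law to a standard exponential, and its mean tends to one.

Let $f(\sigma)=\PP_\sigma(\zeta_i<\zeta)$. The ratio $\mu(f)/q_i$ is an average of
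$\EE_\sigma[\zeta]$ over $\sigma\in A_i$ \cite[Chapter~7]{BdH}. Clearly
$\mu(f)\ge\mu(A_i)\sim\mu(W_i)$. On the other hand,
\[
\PP_\sigma(X_{t_0}\in W_i)\ge(1-h^{d+1})f(\sigma)-\exp\{-e^{ca}\}.
\]
Integrating with respect to $\mu$ shows that $\mu(f)\sim\mu(W_i)$. Together with
Lemma~\ref{l:select}, this proves \eqref{mean}.

For $l\notin\{i,j(i)\}$ and any $M$, counting stationary transitions gives
\[
\PP_{\pi_i}(\zeta=\zeta_l)\le\pi_i(A_i^c)+S(MT)+\frac{MTq_{il}}{\mu(W_i)}=e^{-M}+o(1).
\]
So, uniformly over starting points in $A_i$, the next metastable set is $A_{j(i)}$
with probability tending to one.

The process started at $\underline0$ lies below the one started from $\pi_0$. With
probability tending to one it therefore stays in $W_0$ up to time $t_0$, and hits
$A_0$ meanwhile. The strong Markov property now gives Theorem~\ref{t:step} and the
joint exponential limit.

For \eqref{addition} it remains to check uniform integrability. Let
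$T^*=\sum_{k<m}T_{i_k}$, and choose $C$ with
$\PP_{\underline0}(\zeta_n\le CT^*)\ge3/4$. With probability tending to one, the
process started at $\underline0$ stays in $W_n$ during $[\zeta_n,\zeta_n+t_0]$. Under
the monotone coupling so does the process started at any $\sigma$. By
Lemma~\ref{l:therm}(b), the latter hits $A_n$ in that interval. Hence
$\sup_\sigma\PP_\sigma(\zeta_n>CT^*+t_0)\le1/2$, which suffices.
\end{proof}

\subsection{The infinite lattice}

Put $k=k(\alpha)$ and $t_\alpha=\exp\{\alpha/h^{d-1}\}$, and let $f$ be an increasing
local function. Such functions determine weak convergence, so Theorem~\ref{t:inf}
follows from Lemmas~\ref{l:persist} and~\ref{l:invade} below. The law of $X_t$ under
$\PP_{\underline0}$ is translation invariant. We may therefore replace $f$ by its
average over the translations in a cube.

\begin{lemma}
\label{l:persist}
$\limsup\EE_{\underline0}[f(X_{t_\alpha})]\le\mu_k(f)$.
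\end{lemma}

\begin{proof}
We dominate the process by one started from a measure in which supercritical
droplets are penalized.

\smallskip\noindent\emph{The penalty.}
Choose a finite $\kappa\le\kappa_k$ with
$\Gamma:=\gamma^{d-1}\kappa^d/d>(d+1)\alpha$, and put $g=(\gamma\kappa)^d$. Consider
profiles $u:\RR^d\to\{0,\dots,n\}$ equal to $k$ outside a bounded set. Write
$\cG(u)=\int(p_u-p_k)$ and $|u|=|\{u\ne k\}|$. Let $u^B$ equal $u$ on $B$ and $k$
elsewhere. By Lemma~\ref{l:record} and the isoperimetric inequality,
\[
\cP(u)\ge\kappa\,\cG(u)_+^\gamma,\qquad\cP(u)\ge d\Gamma\,(|u|/v_0)^\gamma ,
\]
for a suitable $v_0$.

Fix a small $\varepsilon$. Let $Q$ run over the cubes of side $2\ell_0$ with corners
in $\ell_0\ZZ^d$, and set
\[
Y_Q(u)=\max\Big\{\frac{|u^Q|}{v_0},\ \sup_{B\subset Q}\frac{\cG(u^B)}g\Big\},\qquad
\Psi(u)=M\sum_Q(Y_Q(u)-1)_+ ,
\]
where $B$ runs over cubes. The constants $\ell_0$ and $M$ are chosen below.
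Restriction to a convex set does not increase perimeters, so
$\cP\ge d\Gamma Y_Q^\gamma$ for each $Q$.

By averaging over translations, $\RR^d$ can be tiled by cubes $B$ of side $\ell_0$
with $\sum_B\cP(u^B)\le\cP(u)+C|u|/\ell_0$. If $B\subset Q$ and
$Y_Q(u)\le1+\varepsilon$, then
\[
\cG(u^B)\le(1+\varepsilon)\gamma\,\cP(u^B),\qquad|u^B|\le C\cP(u^B).
\]
The other tiles have total volume at most $(2\ell_0)^d\Psi(u)/(M\varepsilon)$. Take
$\ell_0$ large and then $M$ large. Summing over the tiles gives
$|u|\le C\cP+\varepsilon\Psi$ and
$\cG+\varepsilon|u|\le(\gamma+C\varepsilon)\cP+\Psi$. Since $1-\gamma=1/d$, for every $Q$
we have
\begin{equation}
\label{penal}
\cP(u)-\cG(u)+\Psi(u)-\varepsilon|u|\ge\Gamma'\,Y_Q(u)^\gamma,\qquad
\Gamma':=(1-C\varepsilon)\Gamma .
\end{equation}
Here $C$ does not depend on $\varepsilon$, so we may assume $\Gamma'>(d+1)\alpha$.

\smallskip\noindent\emph{A bound uniform in the volume.}
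On the torus of side $\ell_0N\lceil t_\alpha\rceil$, let $\tilde\mu(\sigma)$ be
proportional to $\mu(\sigma)e^{-a\Psi(u_\sigma)}$. We claim that
\begin{equation}
\label{uniform}
\tilde\mu(Y_Q\ge y)\le e^{-(\Gamma'y^\gamma-o(1))a},\qquad0<y\le1 .
\end{equation}
Let $v(r)$ be the volume of $\{u_\sigma\ne k\}$ in the cube of side $r$ concentric
with $Q$. If $Y_Q\ge y$, then $v(2\ell_0)\ge cy$, while $v(r)\le r^d$ for all $r$. So,
given $\eta>0$, there is a fixed $\ell$ such that some $r\in[20\ell_0,\ell/2]$
satisfies
\[
v(r+10\ell_0)-v(r-10\ell_0)\le\eta\,v(r-10\ell_0)=:\eta v .
\]

Take an independent $\sigma'$ from the Gibbs measure $\mu'$ on the torus of side
$2\ell N$, conditioned on $B(k,\delta)$. Identify a cube of side $\ell N$ in this
torus with the one around $Q$. Only boundedly many terms of $\Psi$ depend on the
spins in this cube, so Lemma~\ref{l:typical} applies there. Outside a negligible
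event, averaging gives a concentric lattice cube $U$, of side between $rN$ and
$(r+\ell_0)N$, with at most $C(\eta v+\delta)a$ boundary sites in large clusters.

Perform the exchange of Lemma~\ref{l:swap} in $U$. Call the result $(\xi,\xi')$, with
$\xi'$ on the small torus. Up to errors $C\delta$, the profile of $\xi'$ is $u_\sigma$
in $U$ and $k$ outside, and the profile of $\xi$ is $k$ in $U$ and $u_\sigma$ outside.
The cubes of the penalty which meet $\partial U$ lie in the annulus chosen above.
Hence
\[
\Psi(u_\xi)+\Psi(u_{\xi'})\le\Psi(u_\sigma)+CM(\eta v+\delta),\qquad
|u_{\xi'}|\ge v-C\delta,\qquad Y_Q(u_{\xi'})\ge y-C\delta .
\]
If $\eta$ is small compared with $\varepsilon/M$, we obtain
\[
\tilde\mu(\sigma)\mu'(\sigma')\le\tilde\mu(\xi)\mu'(\xi')
\exp\{a[-\Psi(u_{\xi'})+\varepsilon|u_{\xi'}|+CM\delta]\}.
\]
There are $O(N)$ choices of $U$, and for each of them the exchange is injective. Sum
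over $\xi$. Estimate the sum over $\xi'$ and the factor $\mu'(B(k,\delta))$ by
Theorem~\ref{t:ldp} and Varadhan's lemma. As $\delta\downarrow0$, the relevant
profiles of $\xi'$ converge to profiles equal to $k$ outside the cube of side
$\ell$. Then \eqref{penal} gives \eqref{uniform}.

\smallskip\noindent\emph{The dynamics.}
Choose $y<1$ with $\Gamma'y^\gamma>(d+1)\alpha$. The heat bath dynamics for
$\tilde\mu$ and for $\mu$, both started from $\tilde\mu$, coincide as long as all the
$Y_Q$ are below $y$. The first one is stationary. There are $O(t_\alpha^d)$ cubes
$Q$, and each $Y_Q$ is affected by $O(N^dt_\alpha)$ updates on average. By
\eqref{uniform}, the two processes coincide up to time $t_\alpha$ with probability
tending to one.

By \eqref{uniform} with small $y$ and Lemma~\ref{l:typical}(c), the average of $f$
over $Q$ has $\tilde\mu$--mean tending to $\mu_k(f)$. Monotonicity proves the lemma
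on this torus. Its side is much larger than $t_\alpha$, so finite speed of
propagation \cite{Ma} proves it on $\ZZ^d$.
\end{proof}

For the opposite bound we first describe the deep wells of a box.

\begin{lemma}
\label{l:deep}
Let $\Gamma'>0$ exceed $\Gamma_i$ for all $i<k$. There is $C$, independent of $\ell$,
such that every profile $v$ in the box with $\cF(v)<\infty$ and $V_v\ge\Gamma'$
satisfies $v\ge k$ at distance more than $C$ from the boundary.
\end{lemma}

\begin{proof}
Suppose that $v\ge i$ on a cube $Q$, with $i<k$. We show that $v\ge i+1$ in $Q$, except
within a bounded distance of $\partial Q$. The lemma then follows by induction.

Put $\cF_i=\cP-\cG_i$. Let $w$ be a droplet in the phase $i$ supported in $Q$. We
define $v\vee w$ to be $v$ outside $Q$, and $v\wedge w$ to be $i$ outside $Q$.
Submodularity of the perimeters gives
\begin{equation}
\label{sub}
\cF(v\vee w)-\cF(v)\le\cF_i(w)-\cF_i(v\wedge w).
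\end{equation}
Dilating a nearly optimal droplet gives a continuous path $w_t$, $0\le t\le1$, with
$w_0\equiv i$, $\max_t\cF_i(w_t)<\Gamma'$ and $\cF_i(w_1)<0$. Its supports have
bounded diameter. If $\cF_i(v\wedge w_t)\ge0$ for all $t$, then by \eqref{sub} the
path $v\vee w_t$ contradicts $V_v\ge\Gamma'$. So some droplet $u=v\wedge w_t$ has
$\cF_i(u)<0$.

Let $w$ minimize $\cF_i$ among the droplets below $u$, and let it have the least
integral among the minimizers. Then $w\not\equiv i$, and every other droplet below
$w$ has larger $\cF_i$. Apply \eqref{sub} to the translates $w_z$ which are
supported in $Q$. It gives $\cF(v\vee w_z)\le\cF(v)$, with strict inequality unless
$w_z\le v$ on $Q$. The profiles $v\vee w_z$ form a connected set which contains $v$.
Since $V_v>0$, strict inequality is impossible. Hence $v$ lies above all these
translates, and the claim follows.
\end{proof}

\begin{lemma}
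\label{l:invade}
$\liminf\EE_{\underline0}[f(X_{t_\alpha})]\ge\mu_k(f)$.
\end{lemma}

\begin{proof}
Choose $\alpha'<\alpha$, and $\Gamma'<(d+1)\alpha'$ as in Lemma~\ref{l:deep}. Fix a
large $\ell$. Take wells for the box at a level $\theta<\Gamma'$ so small that
$\Gamma'<(d+1)(\alpha'-\theta)$. Put
\[
T=e^{\alpha'a},\qquad t_1=(2d(\ell N)^d+1)\,t_0 .
\]
Tile $\ZZ^d$ by cubes $\Lambda_z$ of side $\ell N$. Call $\Lambda_z$
\emph{$s$--occupied} if the configuration in it dominates an element of the
translate of $A_s$. We pass freely to subsequences in $h$.

\smallskip\noindent\emph{Every well spreads.}
A cube can be moved onto a neighboring tile by adding and removing single sites,
layer by layer, through at most $2d(\ell N)^d$ boxes. An added site starts at $0$,
and a removed site is set to $0$. After each change, run the dynamics of the current
box for a time $t_0$. By monotonicity this process stays below $X$ in the current
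box.

Each change alters weights by a bounded factor and is boundedly many to one. It
keeps profiles close to $M_s$ inside $W_s$, also when the reference cube is shifted.
So it maps the law $\pi_s$ of one box to a law which gives mass at least
$1-e^{-ca}$ to the set $A_s$ of the next box, by Lemma~\ref{l:therm}(a). By
\eqref{core}, each step adds an error $O(h^{d+1})$ in total variation. The total
error is $O(h)$. We may also wait in a fixed box for any time between $t_0$ and
$2t_1$, by Lemma~\ref{l:therm}(a).

Thus, if $\Lambda_z$ is $s$--occupied, then with probability $1-o(1)$ it and all its
neighbors are $s$--occupied after a time $t_1$. This uses only the updates in these
tiles. We compare with oriented percolation with finite range dependence and
density $1-o(1)$ \cite{Du}. It follows that $\Lambda_{z'}$ is $s$--occupied at any
prescribed time at least $3t_1(|z-z'|_1+1)$ later, with probability $1-o(1)$,
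uniformly.

\smallskip\noindent\emph{Nucleation.}
Say that the well $s$ is \emph{reached} if, for some $C$, the tile $\Lambda_0$ is
$s$--occupied at time $t$ with probability tending to one, uniformly in $t\ge CT$.

At least one well is reached. Indeed, by Lemma~\ref{l:therm}(b) the box dynamics
started at $\underline0$ hits some fixed $A_s$ before time $t_0$ with probability
bounded below. With probability tending to one this happens in one of the tiles
with $|z|\le T/t_1$, and then the well spreads.

Next, suppose that $s$ is reached and that
\begin{equation}
\label{edge}
q_{ss'}\ge\mu(W_s)e^{-\Gamma'a}.
\end{equation}
We claim that $s'$ is reached. By Lemma~\ref{l:therm}(c) and \eqref{flux}, from any
point of $A_s$ the box dynamics hits $A_{s'}$ within time $3t_0$ with probability at
least $e^{-(\Gamma'+o(1))a}$. Consider the tiles with $|z|\le T/t_1$ at the multiples
of $t_1$ in $[CT,(C+1)T]$. These are $e^{((d+1)(\alpha'-\theta)+o(1))a}$ space--time
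points. By Markov's inequality, at least half of them are $s$--occupied with
probability tending to one. Each of these gives an attempt, and different attempts
use disjoint sets of updates. By the choice of $\theta$, one of them succeeds with
probability tending to one. Then $s'$ spreads, which proves the claim.

\smallskip\noindent\emph{A deep well is reached.}
Along a subsequence, each inequality \eqref{edge} either always holds or always
fails. Let $\cR$ be the set of reached wells, and let $s\in\cR$ have the least
$\cF(u_s)$. By the claim,
\[
\capa(A_\cR,A_{\cR^c})\le e^{-(\cF(u_s)+\Gamma'-o(1))a}.
\]
Suppose that $V_{u_s}<\Gamma'$. Then (W3) gives $s'$ with $\cF(u_{s'})<\cF(u_s)$ and
$\Phi(u_s,u_{s'})<\cF(u_s)+\Gamma'$. Thus $s'\notin\cR$, and this contradicts
Lemma~\ref{l:therm}(d).

Hence $V_{u_s}\ge\Gamma'$, and by (W2) the same holds for every profile in $M_s$. By
Lemmas~\ref{l:deep} and~\ref{l:typical}(c), the average of $f$ over the box has
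$\pi_s$--mean at least $\mu_k(f)-C/\ell-o(1)$. At time $t_\alpha-t_0$ the tile
$\Lambda_0$ is $s$--occupied with probability tending to one. Apply \eqref{core} and
monotonicity, and let $\ell\to\infty$.
\end{proof}

\section{Application to the Blume--Capel model}
\label{s:bc}

We label the spins by $-1,0,+1$ and consider, in any dimension $d\ge2$, the
Hamiltonian
\[
H(\sigma)=\sum_{\langle x,y\rangle}(\sigma_x-\sigma_y)^2
-\lambda\sum_x\sigma_x^2-h\sum_x\sigma_x .
\]
Fix $\beta\ge\beta_0$. By spin flip symmetry, the point at which the phases
$\mu_-,\mu_0,\mu_+$ coexist has $h=0$. Let $\lambda_{\rm t}$ be its chemical
potential. We approach it along the line $\lambda=\lambda_{\rm t}+bh$, and put
\[
m^*:=\mu_+(\sigma_0),\qquad
\chi:=b\,\frac{\mu_+(\sigma_0^2)-\mu_0(\sigma_0^2)}{m^*},\qquad
\chi_{\rm c}:=1-2^{-1/(d-1)} .
\]
The same symmetry gives $\tau_1=\tau_2$. Let $w$ be the least $\tau_1$--perimeter of
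a set of unit volume, and set
\[
\Gamma^*:=\frac{w^d}d\Big(\frac{d-1}{d\beta m^*}\Big)^{d-1}.
\]

\begin{theorem}
\label{t:bc}
Let $\chi>-1$, and start from the configuration with all spins equal to $-1$. The
barriers of the minus and of the zero phase are
\[
\Gamma_-=\begin{cases}\Gamma^*(1-\chi)^{1-d}&\text{if }\chi\le\chi_{\rm c},\\
2\Gamma^*&\text{if }\chi\ge\chi_{\rm c},\end{cases}
\qquad\qquad\Gamma_0=\Gamma^*(1+\chi)^{1-d}.
\]
In (a) and (b) we consider the torus, in the setting of Theorem~\ref{t:step}.
\begin{enumerate}
\item[(a)] If $\chi<\chi_{\rm c}$, then with probability tending to one the system
settles in the zero phase before the plus phase, and
$\EE[\zeta_+]=(T_-+T_0)[1+o(1)]$.
\item[(b)] If $\chi>\chi_{\rm c}$, then with probability tending to one the system
reaches the plus phase without settling in the zero phase, and
$\EE[\zeta_+]=T_-[1+o(1)]$.
\item[(c)] On $\ZZ^d$, for $(d+1)\alpha\notin\{\Gamma_-,\Gamma_0\}$, the law at time
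$\exp\{\alpha/h^{d-1}\}$ tends to $\mu_-$ if $(d+1)\alpha<\Gamma_-$, to $\mu_0$ if
$\Gamma_-<(d+1)\alpha<\Gamma_0$, and to $\mu_+$ otherwise. The second range is not
empty if and only if $\chi<0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Here $\varphi(s)=\beta(s+bs^2)$, so that
\[
p_0-p_-=\beta m^*(1-\chi),\qquad p_+-p_0=\beta m^*(1+\chi).
\]
Condition~\ref{c:stable} is therefore equivalent to $\chi>-1$. By
Proposition~\ref{p:var}(b),
\[
\kappa_-=\frac w{(\beta m^*)^\gamma}\min\big\{(1-\chi)_+^{-\gamma},\,2^{1/d}\big\},\qquad
\kappa_0=\frac w{(\beta m^*)^\gamma}(1+\chi)^{-\gamma}.
\]
The two entries in the minimum correspond to a droplet of the zero phase and to a
droplet of the plus phase. The first is the smaller one exactly when
$\chi<\chi_{\rm c}$, and Condition~\ref{c:ties} holds for $\chi\ne\chi_{\rm c}$. The
assertions now follow from Theorems~\ref{t:step}, \ref{t:sum} and~\ref{t:inf}.
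\end{proof}

For $b=0$ the two barriers are equal and the zero phase is visited. This is the
fixed temperature counterpart of the zero chemical potential case of
\cite{CN,CNS,LL}. As $\beta\to\infty$ we have $\chi\to b$ and
$\lambda_{\rm t}\to0$. In two dimensions the threshold $\chi_{\rm c}=1/2$ then
becomes the line $h=2\lambda$ of \cite{CO}.

\appendix

\section{General bounds}
\label{s:bounds}

A \emph{contour} is a connected component of the union of the closed unit cubes on
which $\sigma$ is not constant. Its size is its number of cubes. We use the
following standard facts at $h=0$, for $\beta\ge\beta_0$.
\begin{enumerate}
\item[(E1)] The $\mu_i$ are extremal Gibbs measures, and their mixtures are all the
translation invariant Gibbs measures. Under $\mu_i$, almost surely all contours are
finite, each site is enclosed by finitely many of them, and the spin outside them
is $i$. The same holds for the system of two independent copies, with the measures
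$\mu_i\otimes\mu_j$ \cite{Za,FV}.
\item[(E2)] On the torus of side $L$, for each $i$, with probability bounded below
all contours have size at most $\log^2L$ and the spin outside them is $i$ \cite{BK}.
\item[(E3)] On a torus of even side, $k$ given unit cubes are all non constant with
probability at most $(Ce^{-c\beta})^k$. This is the chessboard estimate for
reflections through sites \cite[Chapter~10]{FV}.
\item[(E4)] For one or two copies in a cube of side $L$, the spatial average of a
local function exceeds by $\delta$ its largest mean under translation invariant
Gibbs measures with probability at most $e^{-c(\delta)L^d}$, for large $L$. This
follows from the variational principle \cite{Ge}.
\end{enumerate}

An event is \emph{negligible} if its probability is at most $e^{-Ma}$ for every $M$
and all small $h$. A site is \emph{pure} if at least $9/10$ of the spins in its
window are equal, and \emph{impure} otherwise. Given two configurations, a
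\emph{cluster} is a connected component of $D=\{x:\sigma_x\ne\sigma'_x\}$. It is
\emph{large} if its diameter exceeds a constant $R$, and \emph{small} otherwise.

\begin{lemma}
\label{l:typical}
Consider a torus or a cube of side of order $N$, and any law whose density with
respect to a zero field Gibbs measure is at most $e^{Ca}$. For every $\delta>0$ the
following holds.
\begin{enumerate}
\item[(a)] Outside a negligible event, at most $\delta N^d$ sites are impure.
\item[(b)] With probability at least $1-e^{-(cM-C)a}$, the profile is within $\delta$
of a profile of total variation at most $M$. Here $c$ and $C$ do not depend on
$\delta$ or $M$.
\item[(c)] Let $f$ be a local function, with translates $f_x$. Outside a negligible
event, for each $i$ the sum of $f_x-\mu_i(f)$ over the sites of median $i$ is at most
$\delta N^d$ in absolute value.
\item[(d)] For two independent configurations with such laws there is $R$ such that,
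outside a negligible event, at most $\delta N^d$ sites have equal medians and lie in
large clusters.
\end{enumerate}
\end{lemma}

\begin{proof}
A change of boundary condition costs a factor $e^{Ca}$. We may therefore work with
the zero field measure on an even torus of side $L\le CN$.

Let $\sigma^{(r)}$ be obtained by erasing the contours of size at most $r$, that is,
by filling each outermost one with the spin found just outside it. Put $r=\log^2N$
and $\hat\sigma=\sigma^{(r)}$. We sum over families of contours and use (E3). For any
$g\ge0$ this gives
\[
\mu\Big(\exp\sum_{\text{contours}}g(\text{size})\Big)
\le\exp\Big\{L^d\sum_{s\ge1}(C'e^{-c\beta})^s(e^{g(s)}-1)\Big\}.
\]
Take first $g(s)=s\mathbf 1_{\{s>r\}}$. It follows that $\hat\sigma$ has more than
$Ma$ edges with unequal spins with probability at most $2e^{-cMa}$. In particular,
outside a negligible event it has at most $a\log N$ such edges. It then differs from
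each of its translates by at most $\sqrt N$ on $o(N^d)$ sites.

Take next $g(s)=r^{-1}s^2\mathbf 1_{\{R_1<s\le r\}}$. The right side is then at most
$\exp\{2^{-R_1}L^d/r\}$. A contour of size $s$ encloses at most $Cs^2$ sites. So, for
large $R_1$ and outside a negligible event, $\hat\sigma=\sigma^{(R_1)}$ at all but an
arbitrarily small fraction of the sites.

The spin $\sigma^{(R_1)}_0$ is a local function. Let $\bar f_x$ be the average of the
translates of $f$ over the cube of radius $R_2$ around $x$. By (E1) and the ergodic
theorem, $|\bar f_0-\mu_{\sigma^{(R_1)}_0}(f)|$ has small mean in every phase when
$R_1$ and $R_2$ are large. By (E4), outside a negligible event the spatial average
of $|\bar f_x-\mu_{\hat\sigma_x}(f)|$ is as small as we wish.

With $f=\mathbf 1_{\{\sigma_0=i\}}$, this shows that all but an arbitrarily small
fraction of the sites $x$ are pure and have median $\hat\sigma_x$. Parts (a), (b)
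and (c) follow. For (d), apply (E4) to the indicator that the two copies have the
same spin $\sigma^{(R_1)}_0$ and the origin lies in a large cluster. By (E1), its mean
under each $\mu_i\otimes\mu_j$ is small for large $R_1$ and $R$.
\end{proof}

\begin{lemma}
\label{l:swap}
Consider two systems with the same interaction and field, whose domains contain a
common region.
\begin{enumerate}
\item[(a)] Exchanging the two spins on a set $D'\subset D$ changes the logarithm of
the product of the weights by at most $C$ times the number of edges between $D'$ and
$D\setminus D'$.
\item[(b)] Define the \emph{exchange in $U$} by taking for $D'$ the set $D\cap U$,
minus the small clusters which meet $U^c$. It is an involution. Its cost in (a) is at
most $C$ times the number of boundary sites of $U$ in large clusters.
\item[(c)] Let the domains have side of order $N$, and let $U$ be a macroscopic
polyhedron inside the common region. Suppose that the profiles $u,v$ agree near
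$\partial U$ outside a closed set $Z$, and let $u',v'$ be obtained by exchanging them
in $U$. For each $\delta>0$ there is $\delta'>0$ such that, up to a negligible term,
the two Gibbs measures satisfy
\[
\mu(B(u,\delta'))\,\mu'(B(v,\delta'))\le
e^{(C\mathcal H^{d-1}(\partial U\cap Z)+\delta)a}\,\mu(B(u',\delta))\,\mu'(B(v',\delta)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
All the other terms of the two Hamiltonians are merely permuted, which gives (a).
The exchange preserves $D$, which gives (b).

For (c), translate $U$ by a uniformly chosen lattice vector of length at most
$\eta N$. For small $\eta$, the boundary sites in $Z$ number at most
$(C\mathcal H^{d-1}(\partial U\cap Z)+o_\eta(1))a$. By Lemma~\ref{l:typical}(d), the
other boundary sites in large clusters number at most $C\delta'\eta^{-d}a$ on
average. Choose $\eta$ and then $\delta'$ small, and perform the exchange in the best
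translate. There are only polynomially many translates.
\end{proof}

\begin{lemma}
\label{l:four}
For sets of configurations $\cA,\cB$ and an increasing $f\ge0$,
\[
\mu(f\mathbf 1_\cA)\,\mu(\cB)\le\mu(f\mathbf 1_{\cA\vee\cB})\,\mu(\cA\wedge\cB),
\]
where $\cA\vee\cB$ and $\cA\wedge\cB$ are the sets of pairwise maxima and minima. If
$\sigma$ and $\sigma'$ have at most $\delta N^d$ impure sites, the profiles of
$\sigma\vee\sigma'$ and $\sigma\wedge\sigma'$ are within $2n\delta$ of
$u_\sigma\vee u_{\sigma'}$ and $u_\sigma\wedge u_{\sigma'}$.
\end{lemma}

\begin{proof}
By \eqref{ferro}, $\mu(\sigma)\mu(\sigma')\le\mu(\sigma\vee\sigma')\mu(\sigma\wedge\sigma')$.
The inequality is thus a case of the four functions theorem \cite{AD}. If a site is
pure for both configurations, with medians $i$ and $j$, then the pair of spins is
$(i,j)$ on at least $8/10$ of its window. This gives the second claim.
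\end{proof}

\section{Surface tension and the large deviation principle}
\label{s:tension}

\begin{proof}[Proof of Theorem~\ref{t:ldp}]
In the first five steps the field is zero and $N\to\infty$. By
Lemma~\ref{l:typical}(b), the profile on the torus is exponentially tight. Every
subsequence therefore has a further subsequence with a large deviation principle
\cite[Chapter~3]{FK}. Let $I$ be its good rate function. It is invariant under
translations and under $y\mapsto-y$. It vanishes at the constants by (E2), and it
satisfies $I(u)\ge c\int|\nabla u|-C$. By Lemmas~\ref{l:four} and~\ref{l:swap}(c),
\begin{align}
I(u\vee v)+I(u\wedge v)&\le I(u)+I(v),\label{Isub}\\
|I(u')+I(v')-I(u)-I(v)|&\le C\mathcal H^{d-1}(\partial U\cap Z).\label{Icut}
\end{align}
In \eqref{Icut} the two sums are finite or infinite together. Put
$I_l(E)=I(l-1+\mathbf 1_E)$. Exchanging two constants shows that $I_l(E)$ is at most
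$C$ times the perimeter of $E$ for polyhedra. By lower semicontinuity this holds for
all $E$.

\smallskip\noindent\emph{Step 1: polyhedra.}
Let $S,S'$ be unions of slabs orthogonal to one axis, such that $S\setminus S'$ and
$S'\setminus S$ have disjoint closures. Cutting inside the overlaps in \eqref{Icut}
gives
\[
I_l(E\cap S)+I_l(E\cap S')=I_l(E\cap(S\cup S'))+I_l(E\cap S\cap S').
\]
Let $\ell/\eta$ be a large integer. Cover the torus by slabs of width $3\eta/2$ and
spacing $\eta$, and apply this identity repeatedly. Do so in all the $d$ directions,
and average over the position of the cover. We obtain
\begin{equation}
\label{local}
I_l(E)=\eta^{-d}\int K(E,z)\,dz,\qquad
K(E,z):=\sum_{b\in\{0,1\}^d}(-1)^{|b|}I_l\big(E\cap(z+R_b)\big),
\end{equation}
where $R_b$ is the centered box with sides $(3/2-b_k)\eta$.

Let $E$ be a polyhedron, so that $|K(E,z)|\le C\eta^{d-1}$. If $z+R_0$ misses $E$, then
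$K(E,z)=0$. The same is true if $z+R_0\subset E$, by \eqref{local} for the whole
torus. Near a single face, $K(E,z)$ depends only on the normal $\nu$ and on the
signed distance from $z$ to the face. The points near the edges contribute
$O(\eta)$. Hence $I_l(E)$ equals, up to $O(\eta)$, the integral over $\partial E$ of a
function of $\nu$ which does not depend on $E$. This function is even, by the
symmetry $y\mapsto-y$, and it is bounded uniformly in $\eta$. Let $\tau_l$ be a
pointwise limit point as $\eta\to0$. Then $I_l(E)=\int_{\partial E}\tau_l(\nu)$ for
all polyhedra.

Testing the lower bound on $I$ with many thin parallel plates gives $\tau_l\ge c$ on
the unit sphere. We extend $\tau_l$ by homogeneity.

\smallskip\noindent\emph{Step 2: general sets.}
Define $\hat I(f)=\int I_l(\{f>t\})\,dt$. The set function $I_l$ is submodular and
lower semicontinuous. So $\hat I$ is convex, positively homogeneous and lower
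semicontinuous on $L^1$ \cite{CGL}. It is bounded by $C\int|\nabla f|$, and is
therefore continuous on $W^{1,1}$.

By the coarea formula, $\hat I(f)=\int\tau_l(\nabla f)$ for piecewise affine $f$.
Lower semicontinuity along zigzag approximations of a locally affine function shows
that $\tau_l$ is convex. Thus it is a norm, and the formula extends to smooth $f$.

Let $f_\eta$ be a mollification of $\mathbf 1_E$. Convexity and translation
invariance give $\hat I(f_\eta)\le I_l(E)$, and lower semicontinuity gives
$I_l(E)\le\liminf\hat I(f_\eta)$. Since
$\int\tau_l(\nabla f_\eta)\to\Per_{\tau_l}(E)$, we conclude that
$I_l=\Per_{\tau_l}$.

\smallskip\noindent\emph{Step 3: perfect wetting.}
Repeated use of \eqref{Isub} with constant $v$ gives $I(u)\ge\cP(u)$. Suppose that,
for each $l$, the closure of $\{u\ge l+1\}$ lies in the interior of $\{u\ge l\}$. Then
$u\vee l$ and $u\wedge l$ are obtained by exchanging $u$ and the constant $l$ along a
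surface near which $u=l$. So \eqref{Icut} gives $I(u)=\cP(u)$.

For a general $u$ with $\cP(u)<\infty$, let $f_\eta$ be a mollification of $u$. For
$0<s<1$, the sets $\{f_\eta>l-1+s\}$ are nested as above, and they converge to
$\{u\ge l\}$. For each norm, the coarea formula and Jensen's inequality bound the
integral of the perimeters of the level sets of $f_\eta$ by that for $u$. Together
with lower semicontinuity, this shows that along a subsequence the perimeters
converge for almost every $s$. Hence $I(u)\le\cP(u)$.

\smallskip\noindent\emph{Step 4: independence of the subsequence.}
Fix $l$ and a unit vector $\nu$. Let $\tau$ and $\tau'$ be the values of $\tau_l(\nu)$
along two subsequences, possibly with different $\ell$. We prove that
$\tau\le\tau'$ by paving a large interface with small ones.

Let $f^i(\sigma)$ be the probability that the origin lies in a large cluster when
$\sigma$ is compared with an independent sample of $\mu_i$. It is a local function,
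and $\mu_i(f^i)\to0$ as $R\to\infty$ by (E1). Let $\Pi(w,t)$ be the centered box, in
lattice units, with height $t$ in the direction $\nu$ and a cubic base of side $w$.

Fix a small $\delta$. Take $N_0$ in the second subsequence, and put $w=N_0/(4d)$ and
$U=\Pi((1-\delta)w,2\delta w)$. On the corresponding torus, let $\cA$ be the event
that
\[
\sum_{\operatorname{dist}(x,\partial U)\le2d}f^{l-1}_x+
\sum_{x\in\Pi((1-3\delta)w,\,4d)}f^l_x\ \le\ \delta w^{d-1}.
\]
Consider the configurations whose profile is very close to $l$ on
$\Pi((1-2\delta)w,\delta w)$ and to $l-1$ elsewhere. By Lemma~\ref{l:typical}(c) and
averaging over translations shorter than $\delta w/10$, all but a negligible set of
them have a translate in $\cA$. So, for suitable $R$ and large $N_0$, the probability
of $\cA$ is at least $\exp\{-(2\tau'+C\delta)w^{d-1}\}$.

Keep $N_0$ fixed and let $N\to\infty$ along the first subsequence. Put $w'=N/(4d)$
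and $E=\Pi(w',\delta w')$. Tile the two large faces of $E$ by cubes of side $w$, and
place on each of them a lattice translate of $U$. Take the following independent
samples:
\begin{itemize}
\item $\sigma$ and $\sigma'$ on the large torus, conditioned on the events in (E2)
with outside spins $l-1$ and $l$;
\item for each translate of $U$, a configuration of the small torus conditioned
on $\cA$.
\end{itemize}
By translation invariance and Lemma~\ref{l:typical}(c), the local laws of $\sigma$ and
$\sigma'$ converge to $\mu_{l-1}$ and $\mu_l$.

Exchange $\sigma$ with each small configuration in the corresponding translate of
$U$. Then exchange the result with $\sigma'$ in $E$. By the definition of $\cA$, the
expected total cost is at most $C\delta(w')^{d-1}$. With probability at least $1/2$
the cost is at most twice this. The composite map is injective. The two large
configurations it produces have profiles close to $l-1+\mathbf 1_E$ and
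$l-1+\mathbf 1_{E^c}$. Comparing weights gives
\[
4\tau(w')^{d-1}-o(a)\le2(w'/w)^{d-1}(2\tau'+C\delta)w^{d-1}+C\delta(w')^{d-1}.
\]
Thus $\tau\le\tau'+C\delta$. Let $\delta\downarrow0$ and exchange the roles of the two
subsequences. This proves the theorem on the torus at zero field.

\smallskip\noindent\emph{Step 5: boxes.}
Embed the box $\Lambda$ in the torus of side $2\ell N$. The measure in the box is the
torus measure conditioned on $\sigma=0$ outside $\Lambda$. Apply Lemma~\ref{l:four}
with $f=1$. Let $\cA$ consist of configurations which vanish outside $\Lambda$ and
have profile close to $u$, and $\cB$ of torus configurations with profile close to
$0$, all with few impure sites. The elements of $\cA\wedge\cB$ vanish outside
$\Lambda$, those of $\cA\vee\cB$ have profile close to $u$, and
$\mu(\cB)=e^{-o(a)}$. With exponential tightness, this gives the upper bound with
rate $\cP$.

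The measure in the box is dominated by $\mu_0$, so its profile tends to $0$. If $u$ is
supported in the open cube, the lower bound follows from Lemma~\ref{l:swap}(c),
applied to the box with profile $0$ and the torus with profile $u$. A general $u$ is
approximated by its contractions towards the center.

\smallskip\noindent\emph{Step 6: the field.}
The quantity $h\sum_x\varphi(\sigma_x)$ is bounded by $Ca$. By
Lemma~\ref{l:typical}(c), for every $\delta>0$ it is within $\delta a$ of
$a\int p_{u_\sigma}$ outside a negligible event. Varadhan's lemma turns the rate
function $\cP$ into $\cF-\min\cF$, in both geometries.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} R.~Ahlswede, D.E.~Daykin, An inequality for the weights of two
families of sets, their unions and intersections. Z. Wahrsch. Verw. Gebiete 43
(1978).

\bibitem{vdB} J.~van den Berg, A uniqueness condition for Gibbs measures, with
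application to the 2-dimensional Ising antiferromagnet. Comm. Math. Phys. 152
(1993).

\bibitem{Bo} T.~Bodineau, The Wulff construction in three and more dimensions.
Comm. Math. Phys. 207 (1999).

\bibitem{BGW} T.~Bodineau, B.~Graham, M.~Wouts, Metastability in the dilute Ising
model. Probab. Theory Related Fields 157 (2013); arXiv:1109.0449.

\bibitem{BIV} T.~Bodineau, D.~Ioffe, Y.~Velenik, Rigorous probabilistic analysis of
equilibrium crystal shapes. J. Math. Phys. 41 (2000).

\bibitem{BK} C.~Borgs, R.~Koteck\'y, A rigorous theory of finite-size scaling at
first-order phase transitions. J. Stat. Phys. 61 (1990).

\bibitem{BdH} A.~Bovier, F.~den Hollander, \emph{Metastability: a
Potential-Theoretic Approach}. Springer, 2015.

\bibitem{BL} J.~Bricmont, J.L.~Lebowitz, Wetting in Potts and Blume--Capel models.
J. Stat. Phys. 46 (1987).

\bibitem{CP} R.~Cerf, \'A.~Pisztora, Phase coexistence in Ising, Potts and
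percolation models. Ann. Inst. H. Poincar\'e Probab. Statist. 37 (2001).

\bibitem{CGL} A.~Chambolle, A.~Giacomini, L.~Lussardi, Continuous limits of discrete
perimeters. M2AN Math. Model. Numer. Anal. 44 (2010).

\bibitem{CN} E.N.M.~Cirillo, F.R.~Nardi, Relaxation height in energy landscapes: an
application to multiple metastable states. J. Stat. Phys. 150 (2013);
arXiv:1205.5647.

\bibitem{CNS} E.N.M.~Cirillo, F.R.~Nardi, C.~Spitoni, Sum of exit times in a series
of two metastable states. arXiv:1603.03483.

\bibitem{CO} E.N.M.~Cirillo, E.~Olivieri, Metastability and nucleation for the
Blume--Capel model. Different mechanisms of transition. J. Stat. Phys. 83 (1996).

\bibitem{DMMR} J.~De Coninck, A.~Messager, S.~Miracle-Sol\'e, J.~Ruiz, A study of
perfect wetting for Potts and Blume--Capel models with correlation inequalities.
J. Stat. Phys. 52 (1988).

\bibitem{Du} R.~Durrett, Ten lectures on particle systems. Lecture Notes in Math.
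1608, Springer, 1995.

\bibitem{FK} J.~Feng, T.G.~Kurtz, \emph{Large Deviations for Stochastic Processes}.
American Mathematical Society, 2006.

\bibitem{FV} S.~Friedli, Y.~Velenik, \emph{Statistical Mechanics of Lattice
Systems}. Cambridge University Press, 2017.

\bibitem{GMV} A.~Gaudilli\`ere, P.~Milanesi, M.E.~Vares, Asymptotic exponential law
for the transition time to equilibrium of the metastable kinetic Ising model with
vanishing magnetic field. J. Stat. Phys. 179 (2020); arXiv:1809.07044.

\bibitem{Ge} H.-O.~Georgii, \emph{Gibbs Measures and Phase Transitions}, second
edition. De Gruyter, 2011.

\bibitem{Ha} T.E.~Harris, A correlation inequality for Markov processes in partially
ordered state spaces. Ann. Probab. 5 (1977).

\bibitem{JS} M.~Jerrum, A.~Sinclair, Approximating the permanent. SIAM J. Comput. 18
(1989).

\bibitem{LL} C.~Landim, P.~Lemire, Metastability of the two-dimensional
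Blume--Capel model with zero chemical potential and small magnetic field. J. Stat.
Phys. 164 (2016); arXiv:1512.09286.

\bibitem{LLM} C.~Landim, P.~Lemire, M.~Mourragui, Metastability of the
two-dimensional Blume--Capel model with zero chemical potential and small magnetic
field on a large torus. arXiv:1806.07631.

\bibitem{MO} F.~Manzo, E.~Olivieri, Dynamical Blume--Capel model: competing
metastable states at infinite volume. J. Stat. Phys. 104 (2001).

\bibitem{Ma} F.~Martinelli, Lectures on Glauber dynamics for discrete spin models.
Lecture Notes in Math. 1717, Springer, 1999.

\bibitem{OV} E.~Olivieri, M.E.~Vares, \emph{Large Deviations and Metastability}.
Cambridge University Press, 2005.

\bibitem{Os} W.~Ostwald, Studien \"uber die Bildung und Umwandlung fester K\"orper.
Z. Phys. Chem. 22 (1897).

\bibitem{Sc} R.H.~Schonmann, Slow droplet-driven relaxation of stochastic Ising
models in the vicinity of the phase coexistence region. Comm. Math. Phys. 161
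(1994).

\bibitem{SS} R.H.~Schonmann, S.B.~Shlosman, Wulff droplets and the metastable
relaxation of kinetic Ising models. Comm. Math. Phys. 194 (1998).

\bibitem{Sh} S.~Sheffield, \emph{Random Surfaces}. Ast\'erisque 304 (2005).

\bibitem{ST} I.N.~Stranski, D.~Totomanow, Keimbildungsgeschwindigkeit und
Ostwaldsche Stufenregel. Z. Phys. Chem. A 163 (1933).

\bibitem{Za} M.~Zahradn\'ik, An alternate version of Pirogov--Sinai theory. Comm.
Math. Phys. 93 (1984).

\end{thebibliography}

\end{document}
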